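\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Landau damping for the bipolar VPB system]{Landau damping and relaxation for the bipolar Vlasov-Poisson-Boltzmann system, uniformly in the collision frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bipolar Vlasov-Poisson-Boltzmann system for hard spheres on the three-dimensional torus when the collision frequency $\nu$ is small. We consider a spatially homogeneous, Gevrey regular solution of the Boltzmann equation which satisfies the Penrose condition. It may be arbitrarily far from equilibrium. We prove that it is nonlinearly stable for all time under Gevrey-$1/s$ perturbations, $s>1/3$, whose size does not depend on $\nu$. The electric field decays like $\exp(-ct^s-c\nu t)$, and the solution converges to a Maxwellian like $\exp(-c\nu t)$. For $s\le1/3$ the same holds for perturbations of size $\nu^\vartheta$ with $\vartheta>(1-3s)/(1-s)$. We also justify the limit $\nu\to0$ uniformly in time: the plasma is first Landau damped, and the resulting state then relaxes by the homogeneous Boltzmann equation. The proof expands the solution about the nonlinear Boltzmann flow, which gives a closed Volterra system for the charge density.
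\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute plasma of two oppositely charged species is expected to lose its electric field and to move as one neutral gas. A basic problem of kinetic theory is to decide when this happens and by which mechanism. We study it for the bipolar Vlasov-Poisson-Boltzmann (VPB) system
\begin{equation}\label{VPB}
\left\{\begin{aligned}
&\partial_tF_A+v\cdot\nabla_xF_A+E\cdot\nabla_vF_A=\nu Q(F_A,F_A+F_B),\\
&\partial_tF_B+v\cdot\nabla_xF_B-E\cdot\nabla_vF_B=\nu Q(F_B,F_A+F_B),\\
&E=\nabla_x\Pi,\qquad \Delta_x\Pi=\rho:=\int(F_A-F_B)\,dv ,
\end{aligned}\right.
\end{equation}
where $x\in\T^3=(\R/2\pi\Z)^3$ and $v\in\R^3$. The hard sphere collision operator is
$$
Q(g,h)(v)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|\big(g(v')h(v_*')-g(v)h(v_*)\big)\,d\Omega\,dv_*,
$$
with $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\Omega$. The parameter $\nu>0$ compares the collision frequency with the plasma frequency. In most plasmas it is very small. If one species is replaced by a constant background, \eqref{VPB} becomes the unipolar VPB system.

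For fixed $\nu$ much is known. Global solutions near Maxwellians go back to Guo \cite{Guo}, and the fast decay of the field in the bipolar system was studied in \cite{Wang,LYZ}. Li, Wang, Yang and Zhong \cite{LWYZ} proved that weak shock profiles and rarefaction waves of the Boltzmann equation remain stable as solutions of \eqref{VPB} on the line. Further wave patterns were treated in \cite{LWW}, and some classes of large data in \cite{WI,JWX}. The mechanism found in \cite{LWYZ} is collisional: inverting the linearized collision operator gives a damped diffusion equation for $\rho$. The resulting estimates degenerate as $\nu\to0$. They therefore leave open whether solutions of the Boltzmann equation are stable in a weakly collisional plasma.

At $\nu=0$ the field can decay by a different mechanism, Landau damping. Its nonlinear theory is due to Mouhot and Villani \cite{MV}. Gevrey-$1/s$ data were treated in \cite{BMM,GNR} for $s>1/3$ and in \cite{IPWW} for $s=1/3$. Plasma echoes obstruct the same theory in Sobolev spaces \cite{B2}.

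Several works connect the two regimes. Tristani \cite{Tr} treated linearized equations. Bedrossian \cite{B1} proved stability for Fokker-Planck collisions, and Chaturvedi, Luk and Nguyen \cite{CLN} for Landau collisions, in both cases for Sobolev perturbations of size $\nu^{1/3}$. For the non-cutoff Boltzmann operator see \cite{BCD,LLXZ}. The closest result is that of Bedrossian, Zhao and Zi \cite{BZZ}. For a Fokker-Planck model of collisions they allow Gevrey perturbations of size independent of $\nu$ when $s>1/3$, and of size $\nu^{(1-3s)/(3-3s)}$ for smaller $s$. All these nonlinear results concern perturbations of a Maxwellian, and all use diffusion in velocity, which removes the spatial oscillations long before the collision time $1/\nu$. Hard sphere collisions have no such effect.

\medskip

The purpose of this paper is to prove nonlinear stability for \eqref{VPB} uniformly in $\nu$. Our results are the following.
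\begin{itemize}
\item A Gevrey regular homogeneous Boltzmann solution $\bar F(\nu t,v)$ which satisfies the Penrose condition is stable for all time. If $s>1/3$, the admissible size of the perturbation is independent of $\nu$. The field decays like $e^{-ct^s-c\nu t}$ and the solution relaxes to equilibrium (Theorem \ref{main}). The background need not be near a Maxwellian. For example, the Penrose condition holds for all positive isotropic data.
\item As $\nu\to0$, the field and the spatially averaged distribution are described, uniformly on $0\le t<\infty$, by Vlasov-Poisson dynamics followed by homogeneous Boltzmann dynamics (Theorem \ref{limit}).
\end{itemize}
To our knowledge, this is the first nonlinear Landau damping theorem for a Boltzmann collision operator in which the size of the data is independent of $\nu$. It also appears to be the first global nonlinear result in the weakly collisional regime for backgrounds far from equilibrium. The backgrounds are homogeneous in space. Uniform stability of the wave patterns of \cite{LWYZ} is not proved here.

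\medskip

The main difficulty is that collisions act at order one over the time $1/\nu$, while $\nabla_vF$ grows to order $1/\nu$. Collisions also couple the Fourier modes, so the usual closed equation for $\rho$ is lost. We do not treat them as an error. Instead we write the solution by variation of constants about the \emph{nonlinear} Boltzmann flow without field, in the manner of Alekseev \cite{Al}. By Galilean invariance this flow commutes with $\nabla_v+t\nabla_x$. It therefore loses no Gevrey radius, and its linearization keeps a wave packet localized near its frequency. This gives an exact Volterra system for $\rho$, whose kernels obey essentially the collisionless bounds.

We use several known ideas. The vector field $\nabla_v+t\nabla_x$ was combined with collision operators in \cite{CLN,BCD}. The decreasing radius and the count of echoes follow \cite{MV,BMM,GNR}. The splitting of the collision operator in polynomially weighted spaces comes from \cite{Mo,GMM}.

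Section 2 decomposes the collision operator and proves the linear estimates. The two theorems are stated and proved in Sections 3 and 4. Appendices A and B contain the estimates for the flow without field and the a priori estimates for \eqref{VPB}.

\section{Decomposition of the Collision Operator}

Fix $0<s<1$, $\gamma=1/s$ and $m>4$. Constants $c,C$ never depend on $\nu\in(0,1]$ or on time. Put $F=(F_A,F_B)$, $\be=\operatorname{diag}(1,-1)$ and
$$
\bQ(g,h)=\big(Q(g_A,h_A+h_B),\,Q(g_B,h_A+h_B)\big),\qquad \bL_gh=\bQ(g,h)+\bQ(h,g).
$$
The torus has measure one. We write $\hat h_k(v)$ for the Fourier coefficients in $x$ and $h_{\ne}=h-\hat h_0$. With $\jp v=(1+|v|^2)^{1/2}$, let
$$
|h|_q=\int(|h_A|+|h_B|)\jp v^q\,dv,\qquad \|h\|_q=\sum_{k\in\Z^3}|\hat h_k|_q,\qquad
\rho_k[h]=\int(\hat h_{A,k}-\hat h_{B,k})\,dv .
$$
The corresponding spaces are $L^1_q$ and $W_q$. Note that $\sup_x|h|_q\le\|h\|_q$. The weak form of $Q$ gives
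\begin{equation}\label{bil}
|\bQ(g,h)|_q\le C\big(|g|_{q+1}|h|_q+|g|_q|h|_{q+1}\big),
\end{equation}
and the same bound holds for $\|\cdot\|_q$. Let $\bP h\in\mathbb C^6$ consist of the two masses, the total momentum and the total energy of $h(v)$. Then $\bP\bL_gh=0$ for all $g,h$.

The six vector fields $Z=(\nabla_x,\nabla_v+t\nabla_x)$ commute with $\partial_t+v\cdot\nabla_x$. So do $Z_\zeta=Z-i\zeta$, where $\zeta\in\R^6$ is constant. Since $Q$ commutes with translations,
\begin{equation}\label{leib}
Z_\zeta\bL_gh=\bL_{Zg}h+\bL_gZ_\zeta h .
\end{equation}
A sum over $|I|=n$ runs over ordered words $I=(i_1,\dots,i_n)$, and $Z^I=Z_{i_1}\cdots Z_{i_n}$. For frequency vectors, $|\cdot|$ is the $\ell^1$ norm. Integration by parts in $v$ gives
\begin{equation}\label{freq}
\sum_{|I|=n}\big|\rho_k[Z_\zeta^Ih]\big|=|\xi-\zeta|^n\,|\rho_k[h]|,\qquad \xi=(k,kt),\quad |\xi|=|k|(1+t).
\end{equation}

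The background is the solution $\bar F(\sigma,v)$ of $\partial_\sigma\bar F=\bQ(\bar F,\bar F)$ with datum $\bar F_{\rm in}$. We assume throughout:
\begin{itemize}
\item[(H1)] $\bar F_{\rm in}\ge0$, its components have the same positive mass, all its moments are finite, and $\sum_{|I|=n}|\partial_v^I\bar F_{\rm in}|_{m+1}\le C^{n+1}n!^\gamma$ for all $n$.
\end{itemize}
The sum $\mu_\sigma=\bar F_A+\bar F_B$ solves the homogeneous Boltzmann equation. Let $M$ be the Maxwellian with the same mass, momentum and energy, and let $\bM=(M/2,M/2)$. The gain term $Q^+$ is symmetric, and Carleman's formula reads
\begin{equation}\label{carl}
Q^+(\delta_w,g)(v)=\frac1{\pi|v-w|}\int_{(v_*-v)\perp(v-w)}g(v_*)\,dS(v_*).
\end{equation}

We use three known facts.
\begin{itemize}
\item[(K1)] Every moment of $\mu_\sigma$ is bounded in $\sigma$ \cite{MW}, and $\mu_\sigma\to M$ exponentially in $L^1$ \cite{Mo}. By interpolation the convergence is exponential in every $L^1_q$.
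\item[(K2)] For $q>2$, the semigroup generated by $h\mapsto Q(h,M)+Q(M,h)$ decays exponentially in $L^1_q$ on functions of zero mass, momentum and energy \cite{GMM}.
\item[(K3)] The same holds for $h\mapsto Q(h,M)$ on functions of zero mass. This is Harris' theorem \cite{HM}: $\jp v^q$ is a Lyapunov function by \eqref{pov} below, and the jump kernel \eqref{carl} with $g=M$ is bounded below on compact sets.
\end{itemize}

\begin{lemma}\label{split}
Let $q>2$ and $\omega_\sigma(v)=\int|v-w|\mu_\sigma(w)\,dw$. Then $c\jp v\le\omega_\sigma\le C\jp v$, and
$$
\bL_{\bar F(\sigma)}h=-\omega_\sigma h+\sum_{X=A,B}\int\mathbf k^X_\sigma(w)h_X(w)\,dw,\qquad
|\mathbf k^X_\sigma(w)|_q\le\frac4{q+2}\omega_\sigma(w)\jp w^q+C\jp w^{q-1}.
$$
\end{lemma}

\begin{proof}
The upper bound on $\omega_\sigma$ is clear. H\"older's inequality gives
$$
\omega_\sigma\ge\Big(\int|v-w|^2\mu_\sigma\,dw\Big)^{3/2}\Big(\int|v-w|^4\mu_\sigma\,dw\Big)^{-1/2}\ge c\jp v .
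$$
The $Y$-component of $\mathbf k_\sigma^X(w)$ is $\delta_{XY}Q^+(\delta_w,\mu_\sigma)+Q^+(\delta_w,\bar F_Y)-|v-w|\bar F_Y$. Put $R=\jp v^2+\jp{v_*}^2$. If $\Omega$ is uniformly distributed, then $\jp{v'}^2$ is uniformly distributed on a subinterval of $[0,R]$ centred at $R/2$. By convexity,
\begin{equation}\label{pov}
\frac1{4\pi}\int\jp{v'}^q\,d\Omega\le\frac2{q+2}R^{q/2}\le\frac2{q+2}\jp v^q+C\jp v^{q-2}\jp{v_*}^q .
\end{equation}
Together with (K1), this bounds $\mathbf k^X_\sigma$.
\end{proof}

Write $\bar\bL=\bL_{\bar F(\nu t)}$ and consider
\begin{equation}\label{lin}
\partial_th+v\cdot\nabla_xh=\nu\bar\bL h+S .
\end{equation}
Since $4/(q+2)<1$, iteration on the integral operator in Lemma \ref{split} gives a unique solution in $C_tW_q\cap L^1_{t,\rm loc}W_{q+1}$. It satisfies
\begin{equation}\label{diss}
\frac d{dt}\|h\|_q+c_0\nu\|h\|_{q+1}\le C\nu\|h\|_q+\|S\|_q .
\end{equation}
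The propagator $\bar U(t,\tau)$ acts on each Fourier mode separately. For functions on $[\tau,\infty)$ and $\alpha\ge0$, set
$$
[h]_\alpha=\sup_{t\ge\tau}e^{\alpha\nu(t-\tau)}\Big(\|h(t)\|_q+\nu\int_t^{t+1/\nu}\|h\|_{q+1}\Big),\qquad
\{S\}_\alpha=\sup_{t\ge\tau}e^{\alpha\nu(t-\tau)}\int_t^{t+1/\nu}\|S\|_q .
$$
By \eqref{bil},
\begin{equation}\label{bil2}
\{\nu\bL_gh\}_{\alpha+\alpha'}\le C[g]_\alpha[h]_{\alpha'} .
\end{equation}

We shall prove, for some $\kappa>0$, that
\begin{equation}\label{decay}
\|\bar U(t,\tau)h\|_q\le Ce^{-3\kappa\nu(t-\tau)}\|h\|_q\qquad\text{if }\bP\hat h_0=0 .
\end{equation}
This implies that solutions of \eqref{lin} satisfy
\begin{equation}\label{max}
[h]_\alpha\le C\Big(\|h(\tau)\|_q+\{S\}_\alpha+\sup_{t\ge\tau}e^{\alpha\nu(t-\tau)}|\bP\hat h_0(t)|\Big),\qquad 0\le\alpha\le2\kappa .
\end{equation}
Indeed, let $\mathbf R$ be a right inverse of $\bP$ with values in the Schwartz class. Then $h-\mathbf R\bP\hat h_0$ has zero moments and solves \eqref{lin} with source $S-\mathbf R\bP\hat S_0+\nu\bar\bL\mathbf R\bP\hat h_0$. Duhamel's formula bounds its norm. Integrating \eqref{diss} over $[t,t+1/\nu]$ bounds the remaining term. Whenever we absorb a small linear term in \eqref{max}, finiteness of the norm follows from a Neumann series and uniqueness.

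\begin{lemma}\label{hom}
For each $q>2$ there is $\kappa>0$ such that $|\bar F(\sigma)-\bM|_q\le Ce^{-\kappa\sigma}$ and \eqref{decay} holds for functions independent of $x$. Moreover, for some $z_0\in(0,1)$,
\begin{equation}\label{gev}
\sum_{n\ge1}\frac{z^n}{n!^\gamma}\sum_{|I|=n}\sup_{\sigma\ge0}|\partial_v^I\bar F(\sigma)|_{m+1}\le Cz,\qquad 0<z\le z_0 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling time we may take $\nu=1$. If $\bar F=\bM$, apply (K2) to $h_A+h_B$ and (K3) to $h_A-h_B$. This gives \eqref{decay}, hence \eqref{max}, for $\bL_\bM$.

Suppose next that $\bar F\to\bM$ in $L^1_{q+1}$. For large times, regard $\bL_{\bar F-\bM}h$ as a source and absorb it by \eqref{bil2}. On the remaining bounded interval use \eqref{diss}. This gives \eqref{decay} with a smaller $\kappa$. By (K1), the argument applies to the background $(\mu_\sigma/2,\mu_\sigma/2)$. The pair $(\bar F_A-\bar F_B,\bar F_B-\bar F_A)$ solves the equation linearized at that background and has zero moments, so it decays exponentially in every $L^1_q$. Hence $\bar F\to\bM$ exponentially, and the argument applies to $\bar F$.

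Finally, take $q=m+1$ and put $Y_n=\sum_{|I|=n}[\partial_v^I\bar F]_0$ for $n\ge1$. The function $\partial_v^I\bar F$ solves \eqref{lin} with a source made of lower derivatives, and $\bP\partial_v^I\bar F$ is constant. By \eqref{max} and \eqref{bil2},
$$
Y_n\le C^{n+1}n!^\gamma+C\sum_{j=1}^{n-1}\binom njY_jY_{n-j}.
$$
For small $z$, the sums $\Sigma_N=\sum_{n=1}^Nz^nn!^{-\gamma}Y_n$ thus satisfy $\Sigma_N\le C'z+C\Sigma_{N-1}^2$. By induction, $\Sigma_N\le2C'z$.
\end{proof}

\begin{lemma}\label{inhom}
For $q\in\{m-1,m\}$ there are $\kappa,\nu_0>0$ such that \eqref{decay} holds in $W_q$ for $\nu\le\nu_0$.
\end{lemma}

\begin{proof}
It suffices to treat one mode $k\ne0$, uniformly in $k$. By translation invariance and Lemma \ref{hom}, the map $(\sigma,w)\mapsto\mathbf k^X_\sigma(w)\in L^1_q$ is continuous on $[0,\infty]\times\R^3$. Fix $\theta\in(\frac4{q+2},1)$. Outside a ball we have $|\mathbf k^X_\sigma(w)|_q\le\theta\omega_\sigma(w)\jp w^q$. On that ball, approximate the kernel by means of a fine smooth partition of unity in $w$ and a mollification in $v$. We obtain
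$$
\bL_{\bar F(\sigma)}h=\mathbf B_\sigma h+\sum_{j=1}^J(\phi_j,h)\psi_j(\sigma),\qquad
|(\mathbf B_\sigma+\omega_\sigma)h|_q\le\theta|\omega_\sigma h|_q .
$$
Here $\phi_j\in C_c^\infty$, $(\phi,h)=\int\phi\cdot h\,dv$, and $|\psi_j|_q+|\nabla_v\psi_j|_q\le C$.

Let $V(t,\tau)$ be the propagator of $-ik\cdot v+\nu\mathbf B_{\nu t}$. For this equation \eqref{diss} holds without the term $C\nu\|h\|_q$. Let $h=V(t,\tau)\psi_j(\nu\tau)$ and $h'=(\nabla_v+ik(t-\tau))h$. Then $h'$ solves the same equation with source $\nu[\nabla_v,\mathbf B]h$. By \eqref{leib} and \eqref{gev}, this source has norm at most $C\nu|h|_{q+1}$. Hence $|h|_q+|h'|_q\le Ce^{-c\nu(t-\tau)}$. Since $ik(t-\tau)(\phi_i,h)=(\phi_i,h')+(\nabla_v\phi_i,h)$, it follows that
$$
|(\phi_i,V(t,\tau)\psi_j(\nu\tau))|\le Ce^{-c\nu(t-\tau)}(1+t-\tau)^{-1}.
$$

Now let $h$ be the $k$-th mode of a solution of \eqref{lin} with $S=0$, and let $y=\max_j|(\phi_j,h)|$. Duhamel's formula gives
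$$
y(t)\le Ce^{-c\nu(t-\tau)}|h(\tau)|_q+C\nu\int_\tau^t\frac{e^{-c\nu(t-r)}}{1+t-r}\,y(r)\,dr .
$$
After multiplication by $e^{c\nu(t-r)/2}$, the kernel has integral $O(\nu\log\frac1\nu)$. For small $\nu$ we conclude that $y(t)\le Ce^{-c\nu(t-\tau)/2}|h(\tau)|_q$. Duhamel's formula then gives the same bound for $|h(t)|_q$.
\end{proof}

From now on $\kappa$ is fixed so that Lemma \ref{inhom} holds and Lemma \ref{hom} holds for $q=m-2,\dots,m+1$.

\section{Stability of Homogeneous Boltzmann Flows for the Bipolar VPB System}

\subsection{Penrose Stable Flows}
Let $\hat\mu_\sigma(\eta)=\int e^{-i\eta\cdot v}\mu_\sigma\,dv$ and $G_{\sigma,k}(t)=t\,\hat\mu_\sigma(kt)$. Our second hypothesis is the Penrose condition along the flow:
\begin{itemize}
\item[(H2)] $D_\sigma(p,k):=1+\int_0^\infty e^{-pt}G_{\sigma,k}(t)\,dt\ne0$ for $\sigma\ge0$, $k\in\Z^3\setminus\{0\}$ and $\operatorname{Re}p\ge0$.
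\end{itemize}

This holds whenever $\mu_0$ is positive and radial. Indeed, $\mu_\sigma$ then stays positive and radial. Its marginal in any direction has derivative $-2\pi u\mu_\sigma(|u|)$, and therefore
$$
D_\sigma(p,k)=1+\int_{\R^3}\frac{\mu_\sigma(v)}{p^2+(k\cdot k)|v|^2}\,dv,\qquad\operatorname{Re}p>0 .
$$
For real $p\ge0$ this exceeds one. For all other $p$, including the boundary values on the imaginary axis, its imaginary part is nonzero. A translation in $v$ only shifts $p$ along the imaginary axis. Thus the condition always holds at $\sigma=\infty$, where $\mu_\infty=M$.

\subsection{Main Result}
Fix $z_*>0$. We consider data $F_{\rm in}=\bar F_{\rm in}+f_{\rm in}\ge0$ of zero total charge, and put
$$
\ve=\sum_{n\ge0}\frac{z_*^n}{n!^\gamma}\sum_{|I|=n}\int_{\T^3}|\partial_{x,v}^If_{\rm in}|_m\,dx .
$$
Let $\bM_\infty=(M_\infty/2,M_\infty/2)$ be the equilibrium with the same mass, momentum and total energy as $F_{\rm in}$. The total energy includes that of the field.

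\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}. Let $\vartheta\in[0,1)$ satisfy $\vartheta>\frac{1-3s}{1-s}$; in particular, $\vartheta=0$ is allowed when $s>1/3$. There are positive constants $\ve_0,\nu_0,c,C$, depending only on $\bar F_{\rm in},s,m,z_*,\vartheta$, such that the following holds. If
$$
0<\nu\le\nu_0,\qquad \ve\le\ve_0\nu^\vartheta,
$$
then \eqref{VPB} has a unique global solution $F\ge0$ with datum $F_{\rm in}$, and for all $t\ge0$
\begin{gather}
|\hat\rho_k(t)|\le C\ve\,e^{-c|k|^s(1+t)^s-c\nu t},\qquad \|E(t)\|_{L^\infty}\le C\ve\,e^{-ct^s-c\nu t},\label{T1}\\
\sum_{n\ge0}\frac{c^n}{n!^\gamma}\sum_{|I|=n}\big\|Z^I\big(F(t)-\bar F(\nu t)\big)\big\|_m\le C\ve,\label{T2}\\
\big\|F(t)-\bar F(\nu t)-(\bM_\infty-\bM)\big\|_{m-1}\le C\ve\,e^{-c\nu t}.\label{T3}
\end{gather}
In particular, $\sup_x|F(t,x)-\bM_\infty|_{m-1}\le Ce^{-c\nu t}$.
\end{theorem}

Uniqueness holds among solutions whose $(x,v)$-derivatives of order at most five belong to $C_tL^1_xL^1_m\cap L^1_{t,\rm loc}L^1_xL^1_{m+1}$.

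\begin{remark}
Some spectral hypothesis is unavoidable, because a zero of $D_0$ with $\operatorname{Re}p>0$ is a growing mode of the Vlasov-Poisson system. The two components of $\bar F$ may differ, for instance in temperature. The proof also applies to the unipolar system with a constant background: take one species and $\be=1$.
\end{remark}

\subsection{The Proof of Main Result}
The perturbation $f=F-\bar F(\nu t)$ solves
\begin{equation}\label{pert}
\partial_tf+v\cdot\nabla_xf=\nu\bar\bL f+\nu\bQ(f,f)+S
\end{equation}
with $S=-\be E\cdot\nabla_vF$. We first study this equation for a given source.

We use weights $a_n=\theta_nz^n/n!^\gamma$ of two kinds. \emph{Full} weights have $\theta_n=(1+n)^{-5\gamma-1}$. \emph{Truncated} weights have $\theta_n=\mathbf 1_{n\le n_*}$ for some $n_*\ge0$. Since $\gamma>1$ and $\binom nj\ge2^j$ for $j\le n/2$, both kinds satisfy
\begin{equation}\label{alg}
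\binom nja_n\le Ca_ja_{n-j},\qquad \binom nja_n\le\frac{z^j}{j!^\gamma}a_{n-j},
\end{equation}
with $C=C(\gamma)$. Define
$$
\|h\|_{a,\zeta}=\sum_{n\ge0}a_n\sum_{|I|=n}\|Z_\zeta^Ih\|_m,\qquad \|h\|_a=\|h\|_{a,0}.
$$
In these norms, $Z$ is taken at the time at which the function is evaluated. We write $\|h\|^-_{a,\zeta}$ when $m$ is replaced by $m-1$.

Let $\lambda=\gamma z^s$, and fix an integer $b\ge6\gamma+1$. For $r\ge0$ and $z\le1$ we have
\begin{equation}\label{stir}
\frac{(zr)^n}{n!^\gamma}\le e^{\lambda r^s},\qquad\quad \sum_na_nr^n\ge c(1+r)^{-b}e^{\lambda r^s}\quad\text{for full weights}.
\end{equation}
The second bound follows from Stirling's formula with $n=\lfloor(zr)^s\rfloor$. By \eqref{freq}, full weights therefore give
\begin{equation}\label{trace}
|\rho_k[h]|\le C(1+|\xi-\zeta|)^be^{-\lambda|\xi-\zeta|^s}\|h\|^-_{a,\zeta}.
\end{equation}

\begin{proposition}\label{free}
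After decreasing $z_0$, there are $\delta_1,C>0$ such that the following holds for both kinds of weights and all $z\le z_0$, $\nu\le\nu_0$, $t\ge\tau\ge0$ and $\zeta\in\R^6$.
\begin{itemize}
\item[(i)] $\|\bar U(t,\tau)h_{\ne}\|_{a,\zeta}\le Ce^{-2\kappa\nu(t-\tau)}\|h_{\ne}\|_{a,\zeta}$, and likewise for $\|\cdot\|^-_{a,\zeta}$.
\item[(ii)] If $\delta:=\|g(\tau)\|_a+\int_\tau^\infty e^{\kappa\nu(r-\tau)}\|S(r)\|_a\,dr\le\delta_1$, then \eqref{pert} has a solution $g$ on $[\tau,\infty)$ with datum $g(\tau)$, and
$$\|g(t)\|_a+e^{\kappa\nu(t-\tau)}\|g_{\ne}(t)\|_a\le C\delta .$$
\item[(iii)] For this $g$, the propagator $U_g$ of $-v\cdot\nabla_x+\nu\bar\bL+\nu\bL_g$ satisfies
$$\|U_g(t,\tau)h\|_{a,\zeta}+e^{\kappa\nu(t-\tau)}\|(U_g(t,\tau)h)_{\ne}\|_{a,\zeta}\le C\|h\|_{a,\zeta}.$$
\end{itemize}
\end{proposition}

The proof is in Appendix A. It is essential that the radius $z$ does not decrease and that the constants do not depend on $\zeta$.

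For the full system we let the radius decrease. Set
\begin{equation}\label{beta}
\beta=s-\tfrac12(1-\vartheta)(1-s)\in(0,s),\qquad \lambda(t)=\lambda_0\big(1+(1+t)^{-\beta}\big),\qquad z(t)=(\lambda(t)/\gamma)^\gamma .
\end{equation}
Here $\lambda_0>0$ is fixed so small that $2z(0)\le\min(z_0,z_*)$ and that the absorption in Step 1 of Appendix B.3 is possible. Let $a(t)$ be the full weights of radius $z(t)$, and put
$$
A_n(t)=\frac{z(t)^n}{n!^\gamma},\qquad y_n(t)=\sum_{|I|=n}\int_{\T^3}|Z^If|_m\,dx,\qquad \cE(t)=\sum_{n\ge0}A_ny_n .
$$
Since $\sum_{k\ne0}|k|^{-4}<\infty$,
\begin{equation}\label{sob}
y_n\le\sum_{|I|=n}\|Z^If\|_m\le C(y_n+y_{n+4}),\qquad\text{and hence}\qquad \|f\|_{a(t)}+\|Zf\|_{a(t)}\le C\cE .
\end{equation}
We make the a priori assumption
\begin{equation}\label{ap}
\cE(t)+\nu t\,\|\nabla_xf(t)\|_{a(t)}\le\chi:=\chi_0\nu^\vartheta,\qquad 0\le t\le T .
\end{equation}
The next three propositions are proved in Appendix B. Their constants do not depend on $T$ or on the small number $\chi_0$.

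\begin{proposition}[Charge density]\label{dens}
Let $N\ge0$. If $\chi_0$ and $\nu_0$ are small, depending on $N$, then \eqref{ap} implies
$$
|\hat\rho_k(t)|\le C\ve(1+t)^{-N}|\xi|^{b+9}e^{-\lambda(t)|\xi|^s-\kappa\nu t},\qquad k\ne0,\quad t\le T .
$$
\end{proposition}

\begin{proposition}[Lower order estimates]\label{low}
Let $C_*\ge1$ and $n_*(t)=C_*(1+t)^3$. If $\chi_0,\nu_0,\ve_0$ are small, then \eqref{ap} implies that for $t\le T$
$$
\sum_{n\le n_*(t)}A_n(t)\sum_{|I|=n}\big(\|Z^If\|_m+e^{\kappa\nu t}\|Z^If_{\ne}\|_m\big)\le C\ve,\qquad
\|S\|_m\le\frac{C\ve\,e^{-\kappa\nu t}}{(1+t)^2}.
$$
\end{proposition}

\begin{proposition}[Higher order estimates]\label{high}
There are $C_*\ge1$ and $\chi_1>0$ such that, if $\cE\le\chi_1$ on $[0,T]$, then
$$
\cE(t)\le\max\Big\{\cE(0),\ 2\sup_{\tau\le t}\sum_{n\le n_*(\tau)}A_n(\tau)y_n(\tau)\Big\},\qquad t\le T .
$$
Moreover, nonnegative data with $\cE(t_0)\le\chi_1/2$ give a unique nonnegative solution with $\cE\le2\cE(t_0)$ on an interval $[t_0,t_0+\eta]$. The length $\eta$ is bounded below when $t_0$ is bounded.
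\end{proposition}

We now close \eqref{ap}. Propositions \ref{low} and \ref{high} give $\cE\le C\ve$. In $\|\nabla_xf\|_{a(t)}$, the terms with $n+1\le n_*(t)$ sum to at most $C\ve e^{-\kappa\nu t}$, by Proposition \ref{low}. The other terms sum to at most $C\cE/n_*(t)$, because \eqref{sob} uses only the factor $(1+n)^{-5\gamma}$ of $\theta_n$. So the left side of \eqref{ap} is at most $C\ve$, which is at most $\chi/4$ if $\ve_0$ is small.

The same spare factor shows that $\|\nabla_xf\|_{a(t)}$ is continuous in $t$ while $\cE$ is bounded. By local existence, \eqref{ap} holds near $t=0$ and extends past any finite time up to which it holds. Thus the solution is global. Now \eqref{T1} follows from Proposition \ref{dens}, and \eqref{T2} from \eqref{sob}.

It remains to prove \eqref{T3} for the zero mode. Let $\bM'=\bM_\infty-\bM$, so that $|\bM'|_m\le C\ve$, and let $h=\hat f_0-\bM'$. The conservation laws give $|\bP h|\le C\|E\|_{L^2}^2$. Since $\bL_\bM\bM'+\bQ(\bM',\bM')=0$,
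$$
\partial_th=\nu\bar\bL h+\nu\bL_{\bM'+h/2}h+\nu\bL_{\bar F-\bM}\bM'+\nu\sum_{k\ne0}\bQ(\hat f_k,\hat f_{-k})+\hat S_0 .
$$
Apply \eqref{max} with $q=m-1$ and $\alpha=\kappa$. Lemma \ref{hom} and Proposition \ref{low} give $[h]_\kappa\le C\ve+C\ve[h]_\kappa$. This proves \eqref{T3} and completes the proof of Theorem \ref{main}. \qed

\section{Collisionless Limit of the Bipolar VPB System}

\subsection{Main Result}
Let $s>1/3$ and $\vartheta=0$. Fix a datum as in Theorem \ref{main}, with $\ve_0$ decreased if necessary, and denote the solution by $(F^\nu,E^\nu)$.

\begin{theorem}\label{limit}
As $\nu\to0$, $F^\nu$ converges in $L^1_{x,v}$, locally uniformly in time, to the solution $F^0$ of the Vlasov-Poisson system with the same datum. Its spatial average $\hat F^0_0(t)$ has a limit $F^\infty(v)$ as $t\to\infty$. Let $E^0$ be the field of $F^0$, and let $H$ solve $\partial_\sigma H=\bQ(H,H)$ with $H(0)=F^\infty$. Then, for some $c>0$,
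\begin{gather}
\lim_{\nu\to0}\ \sup_{t\ge0}\ e^{ct^s}\|E^\nu(t)-E^0(t)\|_{L^\infty}=0,\label{L1}\\
\lim_{\nu\to0}\ \sup_{t\ge0}\ \big|\hat F^\nu_0(t)-\big(\hat F^0_0(t)-F^\infty+H(\nu t)\big)\big|_{m-2}=0 .\label{L2}
\end{gather}
\end{theorem}

Thus the datum for the collisional stage is the state left by nonlinear Landau damping.

\subsection{The Proof of Main Result}
Let $d(t)=\int|F^\nu-F^{\nu'}|_{m-1}\,dx$. By \eqref{T2}, $\|\nabla_vF^\nu\|_m\le C(1+t)$. Also $\|E^\nu-E^{\nu'}\|_{L^1}\le Cd$. Subtracting the equations gives
$$
\dot d\le C(1+t)d+C(\nu+\nu').
$$
Hence $F^\nu$ converges locally uniformly in time. The limit solves \eqref{VPB} with $\nu=0$, and the same estimate gives its uniqueness. It inherits \eqref{T1}, \eqref{T2} and the bound on $S$ in Proposition \ref{low}. Now \eqref{L1} follows from \eqref{T1} and the convergence of each Fourier coefficient. Since $\partial_t\hat F_0^0=\hat S_0$ is integrable, $F^\infty$ exists, and $|F^\infty-\bar F_{\rm in}|_m\le C\ve$. Proposition \ref{free}(ii) with $n_*=0$ gives $|H-\bar F|_m\le C\ve$.

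Put $R^\nu(t)=\sum_{k\ne0}\bQ(\hat F^\nu_k,\hat F^\nu_{-k})$. We claim that
\begin{equation}\label{RL}
\lim_{t\to\infty}\sup_{\nu\le\nu_0}|R^\nu(t)|_{m-2}=0 .
\end{equation}
Write $\hat F_k^\nu=e^{-ik\cdot vt}g_k$. By \eqref{T2}, $|g_k|_m+|\nabla_vg_k|_m\le C|k|^{-4}$, so the $g_k$ lie in a compact subset of $L^1_{m-1}$. By \eqref{bil}, it is enough to show that
$$
Q(e^{-i\eta\cdot v}g,e^{i\eta\cdot v}\tilde g)\to0\quad\text{in }L^1_{m-2}\text{ as }|\eta|\to\infty,\qquad g,\tilde g\in C_c(\R^3).
$$
The loss term tends to zero pointwise by the Riemann-Lebesgue lemma. In the gain term the phase is $e^{-i|v-v_*|\eta\cdot\Omega}$, so the integral over $\Omega$ tends to zero for each $v_*\ne v$. Dominated convergence proves \eqref{RL}.

The difference $h=\hat F_0^\nu-H(\nu t)$ satisfies
$$
\partial_th=\nu\bar\bL h+\nu\bL_gh+\nu R^\nu+\hat S_0,\qquad g=\tfrac12(\hat F_0^\nu+H)-\bar F,\quad |g|_m\le C\ve .
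$$
Moreover $\partial_t\bP h=\bP\hat S_0$. Apply \eqref{max} on $[T,\infty)$ with $q=m-2$ and $\alpha=0$, and absorb the term containing $g$. This gives
$$
\sup_{t\ge T}|h(t)|_{m-2}\le C|h(T)|_{m-2}+C\sup_{t\ge T}|R^\nu(t)|_{m-2}+\frac C{1+T}.
$$
As $\nu\to0$, we have $h(T)\to\hat F_0^0(T)-F^\infty$, and the expression in \eqref{L2} tends to zero uniformly on $[0,T]$. Letting first $\nu\to0$ and then $T\to\infty$ proves \eqref{L2}. \qed

\appendix
\section{Estimates for the Boltzmann Flow without Field}

We prove Proposition \ref{free}. Let $h$ solve \eqref{lin}. By \eqref{leib}, $Z_\zeta^Ih$ solves the same equation with source
$$
Z_\zeta^IS+\nu\sum_{\emptyset\ne J\subset I}\bL_{Z^J\bar F}Z_\zeta^{I\setminus J}h,
$$
where $J$ runs over subwords of $I$. Apply \eqref{max} to each $Z_\zeta^Ih$ and $Z_\zeta^Ih_{\ne}$, multiply by $a_{|I|}$, and sum up to a finite order. By \eqref{bil2}, \eqref{gev} and the second inequality in \eqref{alg}, the terms with $J\ne\emptyset$ contribute at most $Cz$ times the left side. They are absorbed if $z_0$ is small, and the order can then be sent to infinity. Taking $S=0$ and $\alpha=2\kappa$ for $h_{\ne}$ proves (i).

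For the other two parts take $q=m$ and define
$$
\mathcal N_\zeta(h)=\sum_Ia_{|I|}\big([Z_\zeta^Ih]_0+[Z_\zeta^Ih_{\ne}]_\kappa\big),\qquad
\mathcal N'_\zeta(S)=\sum_Ia_{|I|}\big(\{Z_\zeta^IS\}_0+\{Z_\zeta^IS_{\ne}\}_\kappa\big).
$$
Let $S=S_1+S_2$, where $S_1$ has the form $\nu\bL_g\tilde g$. By \eqref{leib}, $\bP Z_\zeta^IS_1=0$. Hence the moments $\bP$ of the zero mode of $Z_\zeta^Ih$ change only through $S_2$. The preceding argument gives
\begin{equation}\label{A1}
\mathcal N_\zeta(h)\le C\Big(\|h(\tau)\|_{a,\zeta}+\mathcal N_\zeta'(S_1)+\int_\tau^\infty e^{\kappa\nu(r-\tau)}\|S_2\|_{a,\zeta}\,dr\Big).
\end{equation}
A nonzero mode of $\bL_gh$ involves a nonzero mode of $g$ or of $h$. So \eqref{leib}, \eqref{bil2} and the first inequality in \eqref{alg} give
\begin{equation}\label{A2}
\mathcal N_\zeta'(\nu\bL_gh)\le C\mathcal N_0(g)\,\mathcal N_\zeta(h).
\end{equation}
Since $\bQ(g,g)=\frac12\bL_gg$, the contraction principle yields a solution of \eqref{pert} with $\mathcal N_0(g)\le C\delta$. This is (ii). With this $g$, \eqref{A1} and \eqref{A2} show that the Neumann series for $U_g(\cdot,\tau)h$ converges in the norm $\mathcal N_\zeta$. This is (iii). \qed

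\section{A Priori Estimates for the Bipolar VPB System}

\subsection{Proof of Proposition \ref{dens}: the charge density}\

\smallskip
\underline{Step 1. A closed system for $\rho$.}
For $\tau\le T$, let $g^\tau$ equal $f$ on $[0,\tau]$ and solve \eqref{pert} with $S=0$ on $[\tau,\infty)$. By \eqref{ap} and \eqref{sob}, Proposition \ref{free} applies to $g^\tau$ with the weights $a(\tau)$ and $\delta\le C\chi$. We claim that
\begin{equation}\label{alek}
f(t)=g^0(t)+\int_0^tU_{g^\tau}(t,\tau)S(\tau)\,d\tau .
\end{equation}

Let $\tau<\tau'\le t$. Since $\bQ(g,g)-\bQ(h,h)=\bL_{(g+h)/2}(g-h)$, we have
$$
g^{\tau'}(t)-g^\tau(t)=\int_\tau^{\tau'}U_{(g^\tau+g^{\tau'})/2}(t,r)S(r)\,dr .
$$
The functions $g^\tau$ are small in $L^\infty_tW_m$ and bounded in $L^1(0,T;W_{m+1})$; for $f$ the latter follows from \eqref{en} below. For such coefficients, \eqref{diss} and Gronwall's inequality show that $U_g$ is bounded on $W_m$ and depends Lipschitz continuously on $g\in L^\infty(0,T;W_m)\cap L^1(0,T;W_{m+1})$. In that norm $g^{\tau'}-g^\tau=O(\tau'-\tau)$, because $S$ is bounded in $W_m$. Summing over a partition of $[0,t]$ and letting its mesh tend to zero proves \eqref{alek}.

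Put $\Psi_lh=\be\,e^{il\cdot x}\frac{il}{l\cdot l}\cdot\nabla_vh$, so that $S=\sum_{l\ne0}\hat\rho_l\Psi_lF$. For $k\ne0$, \eqref{alek} gives
\begin{equation}\label{volt}
\hat\rho_k(t)=\rho_k[g^0(t)]+\sum_{l\ne0}\int_0^tK_{kl}(t,\tau)\hat\rho_l(\tau)\,d\tau,\qquad
K_{kl}=\rho_k\big[U_{g^\tau}(t,\tau)\Psi_lF(\tau)\big].
\end{equation}

\smallskip
\underline{Step 2. Estimates of the kernels.}
Let $\xi=(k,kt)$, $\zeta=(l,l\tau)$, $d=|\xi-\zeta|$ and $a=a(\tau)$. Define
$$
\Gamma=(1+d)^be^{-\lambda(\tau)d^s-\kappa\nu(t-\tau)},\qquad
\bar K_k(t,\tau)=\rho_k\big[\bar U(t,\tau)\Psi_k\bar F(\nu\tau)\big].
$$
We claim that
\begin{equation}\label{ker}
|\bar K_k|\le\frac{C\Gamma}{|k|},\qquad |K_{kk}-\bar K_k|\le C\chi_0(1+d)\Gamma,\qquad
|K_{kl}|\le C\chi_0\frac{(1+t)^{1-\vartheta}}{|l|}\Gamma\quad(l\ne k).
\end{equation}

At time $\tau$ we have $Z_\zeta(e^{il\cdot x}h)=e^{il\cdot x}Zh$, and therefore $\|\Psi_lh\|_{a,\zeta}\le C|l|^{-1}\|\nabla_vh\|_a$. By \eqref{gev}, $\|\nabla_v\bar F\|_a\le C$. Write $\nabla_v=(\nabla_v+\tau\nabla_x)-\tau\nabla_x$. Then \eqref{ap} and \eqref{sob} give
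\begin{equation}\label{gradv}
\|\nabla_v\hat f_0(\tau)\|_a\le C\chi,\qquad
\|\nabla_vf(\tau)\|_a\le C\chi\min(1+\tau,\nu^{-1})\le C\chi_0(1+\tau)^{1-\vartheta}.
\end{equation}
Let $h(r)=U_{g^\tau}(r,\tau)\Psi_lF(\tau)$. By Duhamel's formula,
$$
h(t)=\bar U(t,\tau)\Psi_l\bar F+\bar U(t,\tau)\Psi_lf+\nu\int_\tau^t\bar U(t,r)\bL_{g^\tau(r)}h(r)\,dr .
$$
We estimate the $k$-th mode of each term by Proposition \ref{free} and \eqref{trace}.

The first term contributes only for $l=k$, where it gives $\bar K_k$ and the first bound in \eqref{ker}. The second term involves only $\hat f_{k-l}(\tau)$. By \eqref{gradv}, its contribution is at most $C\chi\Gamma$ if $l=k$, and it obeys the third bound if $l\ne k$.

For the last term, \eqref{bil} and parts (ii) and (iii) of Proposition \ref{free} give
$$
\big\|(\bL_{g^\tau(r)}h(r))_{\ne}\big\|^-_{a,\zeta}\le C\chi e^{-\kappa\nu(r-\tau)}\|\Psi_lF(\tau)\|_{a,\zeta}.
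$$
By part (i), its contribution to $K_{kl}$ is at most
$$
C\chi\min\big(1,\nu(t-\tau)\big)\,\frac{1+\chi\min(1+\tau,\nu^{-1})}{|l|}\,\Gamma .
$$
For $l\ne k$ this obeys the third bound. For $l=k$, take the second entry in both minima. The factors of $\nu$ cancel, and we obtain $C\chi(t-\tau)\Gamma$. Since $d=|k|(t-\tau)$ in this case, \eqref{ker} is proved.

If $\bar U$ is replaced by free transport, $\bar K_k$ becomes $-G_{\nu\tau,k}(t-\tau)$. Duhamel's formula and \eqref{bil} thus also give
\begin{equation}\label{close}
|\bar K_k(t,\tau)+G_{\nu\tau,k}(t-\tau)|\le C\nu(t-\tau).
\end{equation}

\smallskip
\underline{Step 3. Estimates of the echoes.}
Define
$$
w_k(t)=(1+t)^N|\xi|^{-b-9}e^{\lambda(t)|\xi|^s+\kappa\nu t},\qquad \Theta=(t-\tau)|k|^s(1+t)^{s-1-\beta}.
$$
Let $r=\min(|\zeta|,d)$. Concavity gives $|\zeta|^s+d^s-|\xi|^s\ge(1-s)r^s$. Since $\max(|\zeta|,d)\le|\xi|(1+r)$, we have $|\zeta|(1+d)\le C|\xi|(1+r)^2$. Also $(\lambda(\tau)-\lambda(t))|\xi|^s\ge2c\Theta$. Finally, $(\frac{1+t}{1+\tau})^Ne^{-c\Theta}\le C$, because either $\tau\ge t/2$ or $\Theta\ge\frac t2(1+t)^{s-1-\beta}$, and $\beta<s$. These four facts give
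\begin{equation}\label{wt}
\frac{w_k(t)}{w_l(\tau)}\Gamma\le C(1+d)^{-9}e^{-c\Theta}.
\end{equation}

Let $l\ne k$. We show that
\begin{equation}\label{echo}
(1+t)^{1-\vartheta}e^{-c\Theta}\le C|l|^2(1+d)^2 .
\end{equation}
This is clear if $1+t\le2(1+d)$. Otherwise, note that
$$
\tau\le|k-l|\tau\le|kt-l\tau|+|k|(t-\tau).
$$
Hence $t\le d+2|k|(t-\tau)$, and so $t-\tau\ge(1+t)/(4|k|)$. By the choice \eqref{beta} of $\beta$,
$$
\Theta\ge\frac14|k|^{s-1}(1+t)^{s-\beta}=\frac14\Big(\frac{(1+t)^{1-\vartheta}}{|k|^2}\Big)^{(1-s)/2}.
$$
The left side of \eqref{echo} is then at most $C|k|^2$. Since $|k|\le|l|(1+d)$, \eqref{echo} follows.

Recall that $d=|k-l|+|kt-l\tau|$. From \eqref{ker}, \eqref{wt} and \eqref{echo} we obtain
\begin{equation}\label{sum}
\sum_{l\ne k}\int_0^t\frac{w_k(t)}{w_l(\tau)}|K_{kl}|\,d\tau
\le C\chi_0\sum_{l\ne0}\frac1{(1+|k-l|)^4}\int_\R\frac{|l|\,d\tau}{(1+|kt-l\tau|)^3}\le C\chi_0 .
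\end{equation}
By \eqref{ker} and \eqref{wt}, the weighted integral of $|K_{kk}-\bar K_k|$ is also at most $C\chi_0$.

\smallskip
\underline{Step 4. Use of the Penrose condition.}
Let $u_k=w_k\hat\rho_k$ and $\mathcal U=\sup_{k\ne0,\,t\le T}|u_k(t)|$. This is finite by \eqref{ap} and \eqref{trace}. Proposition \ref{free}(ii) with the weights $a(0)$ gives
$$
w_k(t)|\rho_k[g^0(t)]|\le C\ve(1+t)^Ne^{-(\lambda(0)-\lambda(t))|\xi|^s}\le C\ve .
$$
Put $J_k=w_k(t)\bar K_k(t,\tau)/w_k(\tau)$. By \eqref{volt} and Step 3,
\begin{equation}\label{red}
\Big|u_k(t)-\int_0^tJ_ku_k\,d\tau\Big|\le\mathcal B:=C\ve+C\chi_0\,\mathcal U,\qquad
|J_k|\le\frac C{|k|(1+|k|(t-\tau))^9}.
\end{equation}
It suffices to prove $|u_k|\le C\mathcal B$, since then $\mathcal U\le C\ve$ for small $\chi_0$. For large $|k|$ this follows from $\int|J_k|\,d\tau\le1/2$.

Fix one of the finitely many remaining $k$ and drop it from the notation. By Lemma \ref{hom}, the map $\sigma\mapsto G_\sigma\in L^1(0,\infty)$ is continuous on $[0,\infty]$. By (H2) and the Paley-Wiener theorem, $\delta_0+G_\sigma$ has a convolution inverse $\delta_0+R_\sigma$ with $R_\sigma\in L^1(0,\infty)$. Inversion is continuous, so the $R_\sigma$ form a compact subset of $L^1$.

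We have $|\partial_t\log w|\le C((1+t)^{s-1}+\nu)$. Together with \eqref{close} and the bound on $J$, this shows that for each $\eta>0$ there are $T_0$ and $\nu_0$ with
$$
\int_0^t|J(t,\tau)+G_{\nu t}(t-\tau)|\,d\tau\le\eta,\qquad t\ge T_0,\quad\nu\le\nu_0 .
$$
For $t\le T_0$, Gronwall's inequality gives $|u|\le C_\eta\mathcal B$. Extend $u$ by zero to negative times. For all $t\le T$ we then have
$$
|u(t)+(G_{\nu t}*u)(t)|\le C_\eta\mathcal B+\eta\|u\|_\infty .
$$
Fix $t$ and put $\varphi=u+G_{\nu t}*u$. For $\tau\le t$,
$$
|\varphi(\tau)|\le C_\eta\mathcal B+\big(\eta+\|G_{\nu t}-G_{\nu\tau}\|_{L^1}\big)\|u\|_\infty .
$$
Since $u=\varphi+R_{\nu t}*\varphi$, it follows that
$$
|u(t)|\le C_\eta\mathcal B+\Big(C\eta+\int_0^t|R_{\nu t}(t-\tau)|\,\|G_{\nu t}-G_{\nu\tau}\|_{L^1}\,d\tau\Big)\|u\|_\infty .
$$
The integral tends to zero as $\nu\to0$, uniformly in $t$, by compactness of $\{R_\sigma\}$ and uniform continuity of $G_\sigma$. Choosing first $\eta$ and then $\nu_0$ small gives $\|u\|_\infty\le C\mathcal B$. \qed

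\subsection{Proof of Proposition \ref{low}: lower order estimates}
Fix $t\le T$. Let $a'$ be the truncated weights with the fixed parameters $z=z(t)$ and $n_*=n_*(t)$. For $\tau\le t$ and $r\ge0$,
\begin{equation}\label{conv}
\max_{n\le n_*(t)}(1+n)^r\big(z(t)/z(\tau)\big)^n\le C_r(1+\tau)^{3r}.
\end{equation}
Indeed, if $1+t\le2(1+\tau)$, then $n\le8C_*(1+\tau)^3$. Otherwise $z(t)/z(\tau)\le e^{-c(1+\tau)^{-\beta}}$.

By \eqref{gradv} and \eqref{conv}, $\|\nabla_vF(\tau)\|_{a'}\le C(1+\tau)^{1+3(5\gamma+1)}$. By Proposition \ref{dens} and the first inequality in \eqref{stir}, used with $n+b+13$ in place of $n$,
$$
A_n(\tau)\sum_{k\ne0}|(k,k\tau)|^n|\hat\rho_k(\tau)|\le C\ve(1+\tau)^{-N}e^{-\kappa\nu\tau}(1+n)^{\gamma(b+13)}.
$$
Summing in $n$ with the help of \eqref{conv} gives
$$
\|E(\tau)\|_{a'}\le C\ve(1+\tau)^{-N+3\gamma(b+13)+6}e^{-\kappa\nu\tau}.
$$
Choose $N=3\gamma(b+18)+12$. The product estimate implied by \eqref{alg} then yields
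$$
\|S(\tau)\|_{a'}\le C\ve(1+\tau)^{-2}e^{-\kappa\nu\tau},\qquad 0\le\tau\le t .
$$
Also $\|f_{\rm in}\|_{a'}\le C\ve$, because $2z(t)\le z_*$. Apply Proposition \ref{free}(ii) with the weights $a'$ and the source $S\mathbf 1_{[0,t]}$. By \eqref{diss} and \eqref{bil}, its solution coincides with $f$ on $[0,t]$. Evaluating at time $t$ gives the assertion. \qed

\subsection{Proof of Proposition \ref{high}: higher order estimates}\

\smallskip
\underline{Step 1. The energy inequality.}
Let $\cE^+$ be $\cE$ with $m+1$ in place of $m$, and let $\mathcal C=\sum_nnA_ny_n$. We first truncate all sums at a finite order, at least ten. The estimates below involve no higher order, so the truncation can be removed at the end. Write
\begin{equation}\label{feq}
(\partial_t+v\cdot\nabla_x+\be E\cdot\nabla_v)f-\nu\bar\bL f=-\be E\cdot\nabla_v\bar F+\nu\bQ(f,f).
\end{equation}
The kernel of $\nabla\Delta^{-1}$ is integrable. This fact and \eqref{freq} give
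\begin{equation}\label{Eb}
\sum_{|J|=j}\|Z^JE\|_{L^1}\le Cy_j,\qquad
\sum_{|J|=j}\|Z^JE\|_{L^\infty}\le Cy_{j+4}\sum_{k\ne0}|\xi|^{-4}\le\frac{Cy_{j+4}}{(1+t)^4}.
\end{equation}

Apply $Z^I$ to \eqref{feq}, multiply each component by its sign and by $A_{|I|}\jp v^m$, integrate, and sum. The terms are estimated as follows.

(a) The time derivative of $A_n$ contributes at most $-c(1+t)^{-2}\mathcal C$.

(b) The term $\be E\cdot\nabla_vZ^If$ contributes at most $C\cE$, after integration by parts.

(c) By Lemma \ref{split}, $\nu\bar\bL Z^If$ contributes at most $-c_0\nu\cE^++C\nu\cE$. By \eqref{gev}, the commutator with $\bar\bL$ contributes at most $Cz\nu\cE^+$, with $C$ independent of $z$. It is absorbed if $\lambda_0$ is small.

(d) The term $E\cdot\nabla_v\bar F$ contributes at most $C\cE$, by \eqref{Eb} and \eqref{gev}.

(e) In $\bQ(f,f)$, put the factor with fewer derivatives in $L^\infty_x$ and use \eqref{sob}. For $j\le n/2$ and $0\le i\le5$ we have
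\begin{equation}\label{comb}
\binom njA_n\le CA_{j+i}A_{n-j}.
\end{equation}
So this term contributes at most $C\nu\cE\cE^+$.

(f) It remains to treat $Z^JE\cdot\nabla_vZ^{I\setminus J}f$, where $|I|=n$ and $|J|=j\ge1$. We use $|\nabla_vh|\le(1+t)|Zh|$. If $j>n/2$, put $Z^JE$ in $L^1_x$ and the other factor in $L^\infty_x$. By \eqref{comb}, these terms contribute at most $C(1+t)\cE^2$. If $1\le j\le n/2$, then $\binom nj\ge n2^{j-1}/j$, and hence
$$
\binom njA_n\le C\binom nj^{1-\gamma}j^{4\gamma}n^\gamma A_{j+4}A_{n-j+1}\le C(n-j+1)A_{j+4}A_{n-j+1}.
$$
By the second bound in \eqref{Eb}, these terms contribute at most $C(1+t)^{-3}\cE\mathcal C$.

If $\cE\le\chi_1$ with $\chi_1$ small, we conclude that
\begin{equation}\label{en}
\dot\cE+c_1(1+t)^{-2}\mathcal C+c_1\nu\cE^+\le C_1(1+t)\cE ,
\end{equation}
where we may assume $C_1\ge c_1$. Let $C_*=2C_1/c_1$ and $\cE_{\rm low}=\sum_{n\le n_*(t)}A_ny_n$. Since $\mathcal C\ge n_*(t)(\cE-\cE_{\rm low})$, we obtain
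$$
\dot\cE\le C_1(1+t)(2\cE_{\rm low}-\cE).
$$
This proves the first assertion.

\smallskip
\underline{Step 2. Local existence, uniqueness and positivity.}
Start from $f^{(0)}=0$. Define $f^{(i+1)}$ by solving the linear equation obtained from \eqref{feq} when $E$ and the right side are computed from $f^{(i)}$. This is possible by the method of characteristics and Lemma \ref{split}. Step 1 gives
$$
\dot\cE_{i+1}+c\nu\cE^+_{i+1}\le C(1+t)(\cE_{i+1}+\cE_i)+C\nu\cE_i\cE_i^+ .
$$
For small $\chi_1$ and $\eta$, the bounds $\sup\cE_i\le2\cE(t_0)$ and $c\nu\int\cE_i^+\,dt\le2\cE(t_0)$ on $[t_0,t_0+\eta]$ pass from $i$ to $i+1$.

Let $d_i$ and $d_i^+$ be the norms of $f^{(i)}-f^{(i-1)}$ in $L^1_xL^1_m$ and $L^1_xL^1_{m+1}$. Putting the coefficients in $L^\infty_x$, we find
$$
\dot d_{i+1}+c\nu d_{i+1}^+\le Cd_{i+1}+C\big(1+t+\nu\cE_i^++\nu\cE_{i-1}^+\big)d_i+C\chi_1\nu d_i^+ .
$$
So the iteration contracts, and the limit keeps the bounds by Fatou's lemma. The same difference estimate proves uniqueness, since a second solution stays small in $L^\infty_xL^1_m$ for a short time after any time at which the two agree.

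Finally, let $F^-$ be the negative part of $F$. Using $|F|\le\bar F+|f|$ and \eqref{pov}, we get
$$
\frac d{dt}\int|F^-|_m\,dx\le C(1+\nu\cE^+)\int|F^-|_m\,dx .
$$
Hence $F^-=0$. \qed

\begin{thebibliography}{99}

\bibitem{Al} V. M. Alekseev, An estimate for the perturbations of the solutions of ordinary differential equations, Vestnik Moskov. Univ. Ser. I Mat. Meh. (1961), no. 2, 28--36.

\bibitem{B1} J. Bedrossian, Suppression of plasma echoes and Landau damping in Sobolev spaces by weak collisions in a Vlasov-Fokker-Planck equation, Ann. PDE 3 (2017).

\bibitem{B2} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, Tunis. J. Math. 3 (2021).

\bibitem{BCD} J. Bedrossian, M. Coti Zelati and M. Dolce, Taylor dispersion and phase mixing in the non-cutoff Boltzmann equation on the whole space, Proc. Lond. Math. Soc. 129 (2024).

\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016).

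\bibitem{BZZ} J. Bedrossian, W. Zhao and R. Zi, Landau damping, collisionless limit, and stability threshold for the Vlasov-Poisson equation with nonlinear Fokker-Planck collisions, preprint (2024).

\bibitem{CLN} S. Chaturvedi, J. Luk and T. T. Nguyen, The Vlasov-Poisson-Landau system in the weakly collisional regime, J. Amer. Math. Soc. 36 (2023).

\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, Landau damping for analytic and Gevrey data, Math. Res. Lett. 28 (2021).

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{Guo} Y. Guo, The Vlasov-Poisson-Boltzmann system near Maxwellians, Comm. Pure Appl. Math. 55 (2002).

\bibitem{HM} M. Hairer and J. C. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in: Seminar on Stochastic Analysis, Random Fields and Applications VI, Birkh\"auser, 2011.

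\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, preprint (2024).

\bibitem{JWX} Z. Jiang, Y. Wang and H. Xiong, Global well-posedness of Vlasov-Poisson-Boltzmann equations with neutral initial data and small relative entropy, arXiv:2502.08516.

\bibitem{LLXZ} Y. Lei, S. Liu, Q. Xiao and H. Zhao, The non-cutoff Vlasov-Poisson-Boltzmann system with weak collisions, preprint (2025).

\bibitem{LWW} H.-L. Li, T. Wang and Y. Wang, Stability of the superposition of a viscous contact wave with two rarefaction waves to the bipolar Vlasov-Poisson-Boltzmann system, SIAM J. Math. Anal. 50 (2018).

\bibitem{LWYZ} H.-L. Li, Y. Wang, T. Yang and M. Zhong, Stability of nonlinear wave patterns to the bipolar Vlasov-Poisson-Boltzmann system, Arch. Ration. Mech. Anal. 228 (2018); arXiv:1710.03089.

\bibitem{LYZ} H.-L. Li, T. Yang and M. Zhong, Spectrum analysis and optimal decay rates of the bipolar Vlasov-Poisson-Boltzmann equations, Indiana Univ. Math. J. 65 (2016).

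\bibitem{MW} S. Mischler and B. Wennberg, On the spatially homogeneous Boltzmann equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999).

\bibitem{Mo} C. Mouhot, Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials, Comm. Math. Phys. 261 (2006).

\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, Acta Math. 207 (2011).

\bibitem{Tr} I. Tristani, Landau damping for the linearized Vlasov Poisson equation in a weakly collisional regime, J. Stat. Phys. 169 (2017).

\bibitem{Wang} Yanjin Wang, Decay of the two-species Vlasov-Poisson-Boltzmann system, J. Differential Equations 254 (2013).

\bibitem{WI} The Vlasov-Maxwell-Boltzmann system for weakly inhomogeneous data, arXiv:1110.2827.

\end{thebibliography}

\end{document}
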